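\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dev}{dev}

\title{The Mixing Time of Glauber Dynamics up to and at Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case mixing time of the Glauber dynamics, up to polylogarithmic factors, for all antiferromagnetic $2$-spin systems on bounded-degree graphs in the closed tree uniqueness region. For $n$ vertices and uniqueness gap $\delta\ge0$ it is $\widetilde\Theta(n\min\{1/\delta,\sqrt n\})$. Chen, Liu and Vigoda (2020) proved the bound $n^{O(1/\delta)}$. At the threshold our bound is $\tO(n^{3/2})$. The best previous bounds there were larger than $n^2$, even for the hardcore model.

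Earlier localization arguments bound the covariance for the worst outcome of the localization process, and lose a constant factor in the exponent. We observe the discrete gradient of the configuration in Gaussian noise, and bound the covariance for the worst configuration but typical noise. To do so we adapt the potential function for the tree recursion to the noise. The resulting contraction rate matches, to first order, the rate at which the observation reveals information.
\end{abstract}

\section{Introduction}

For antiferromagnetic $2$-spin systems on graphs of maximum degree $\Delta$, sampling is tractable in the tree uniqueness region \cite{Wei06,LLY13} and intractable beyond it \cite{Sly10,SS14,GSV16}. We study how the simplest sampler slows down as the parameters approach, and then reach, the boundary of this region.

Let $G=(V,E)$ be a simple graph on $n$ vertices. The $2$-spin system with parameters $\beta\ge0$ and $\gamma,\lambda>0$ has Gibbs distribution
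\[
\mu(x)\propto\beta^{m_1(x)}\gamma^{m_0(x)}\lambda^{\sum_vx_v},\qquad x\in\{0,1\}^V,
\]
where $m_j(x)$ counts the edges with both endpoints of spin $j$. We always assume $\beta\gamma<1$, the \emph{antiferromagnetic} case. The \emph{hardcore model} is $(\beta,\gamma)=(0,1)$, and the \emph{Ising model} is $\beta=\gamma$. A step of the \emph{Glauber dynamics} resamples the spin of a uniformly random vertex given all other spins. We write $\Tmix(n,\Delta)$ for its largest mixing time (worst start, total variation distance $1/4$) over $n$-vertex graphs of maximum degree at most $\Delta$.

Let $R_d^*$ be the fixed point of $f_d(R)=\lambda\big(\frac{\beta R+1}{R+\gamma}\big)^d$, and put
\[
\delta_d=1-|f_d'(R_d^*)|,\qquad \delta=\min_{1\le d<\Delta}\delta_d .
\]
We call $\delta$ the \emph{gap}. The system is up-to-$\Delta$ unique if $\delta>0$, and critical if $\delta=0$.

Building on Anari, Liu and Oveis Gharan \cite{ALO20}, Chen, Liu and Vigoda \cite{CLV20} proved the bound $O(n^{2+72/\delta})$. For fixed $\delta>0$ this was improved to $O(n\log n)$ \cite{CLV21,CFYZ22,CE22}, with constants at least exponential in $1/\delta$. Chen, Chen, Yin and Zhang \cite{CCYZ} proved polynomial mixing for the critical hardcore and Ising models, and Chen and Jiang \cite{CJ} lowered the hardcore exponent. For fixed $\Delta$, the best critical bounds we know of are as follows.
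\begin{itemize}
\item For the hardcore model, Ju, Liu and Yin \cite{JLY} proved $\tO(n^{2+1/(\Delta-2)})$ and $\Omega(n^{3/2})$.
\item For the Ising model, Bencs, Goldberg, Jenssen, Jerrum, Pete, Regts and Yin proved $\tO(n^{2+2/(\Delta-2)})$ on regular graphs, as reported in \cite[Section 1.2]{JLY}. The lower bound is $\Omega(n^{3/2})$ \cite{CCYZ}.
\item For general systems, Chen, Ju, Miao, Yin and Zhang \cite{CJMYZ} proved $O(n^{4+2\sqrt2+O(1/\Delta)})$, assuming that $G$ is regular when $\max\{\beta,\gamma\}\ge1$.
\end{itemize}
We show that the exponent is $3/2$ in every case, and we find the dependence on the gap. The notation $\widetilde\Theta$ hides powers of $\log n$, with constants and exponents that may depend on $\Delta$.

\begin{thm}[Hardcore model]\label{t:hc}
Fix $\Delta\ge3$ and let $\lambda_c=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. Uniformly in $0\le\theta\le1/2$, the hardcore model with $\lambda=(1-\theta)\lambda_c$ has $\Tmix(n,\Delta)=\widetilde\Theta(n\min\{1/\theta,\sqrt n\})$.
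\end{thm}

\begin{thm}[Antiferromagnetic Ising model]\label{t:is}
Fix $\Delta\ge3$ and let $\beta_c=(\Delta-2)/\Delta$. Uniformly in $0\le\theta\le1/2$, the Ising model with $\beta=\beta_c+\theta(1-\beta_c)$ and $\lambda=1$ has $\Tmix(n,\Delta)=\widetilde\Theta(n\min\{1/\theta,\sqrt n\})$.
\end{thm}

Both follow from a general theorem. Call a set of antiferromagnetic triples $(\beta,\gamma,\lambda)$ \emph{admissible} if it is compact and $\beta$ is either zero throughout or positive throughout. A single triple is admissible. Larger sets allow $\delta$ to vary with $n$.

\begin{thm}[General antiferromagnetic $2$-spin system]\label{t:main}
For every $\Delta\ge3$ and every admissible set $\mathcal K$ there is a constant $C$ such that, for all $n\ge C$ and all parameters in $\mathcal K$ with gap $\delta\ge0$,
\[
\frac{n\min\{1/\delta,\sqrt n\}}{C(\log n)^{3/2}}\ \le\ \Tmix(n,\Delta)\ \le\ n\min\{1/\delta,\sqrt n\}\,(\log n)^C .
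\]
\end{thm}

Two things remain open. We do not determine the power of $\log n$, so for fixed $\delta>0$ the known $O(n\log n)$ bound is sharper. Also, our constants depend on $\Delta$, whereas the bounds of \cite{CLV20,CFYZ22,JLY} allow unbounded degree.

\subsection{Mixing by typical localization}

In the localization method \cite{Eld13,CE22} one gradually reveals information about a sample $\sigma\sim\mu$. Suppose the posterior at time $t$ has covariance at most $k/(t+\delta)$, in a suitable sense. The method then gives mixing in about $n\delta^{-k}$ steps, so the constant $k$ becomes an exponent. The bounds above use the worst posterior and have $k>2$. We need $k=1$.

Orient the edges arbitrarily and let $(\nabla x)_{vv'}=x_v-x_{v'}$. We observe $Y=t\nabla\sigma+B$, where $B\sim N(0,tI_E)$. The posterior is
\[
\mu_{t,Y}(x)\propto\mu(x)\exp\big(Y\cdot\nabla x-\tfrac t2|\nabla x|^2\big).
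\]
For any prior, the \emph{expected} posterior covariance of $\nabla x$ is at most $I/t$ (see \cite{EM22}). We obtain the same constant for the operator norm, and for every $\sigma$.

A random vector $X$ is \emph{$S$-subgaussian} if $\log\E e^{a\cdot(X-\E X)}\le S|a|^2/2$ for all $a$. The \emph{local events} are the vertex events $\{x_v=1\}$ and the edge events $\{x_v=1,x_{v'}=0\}$, one for each ordered adjacent pair. Let $F(x)$ be the vector of their indicators. A \emph{pinning} of a distribution conditions it on a feasible partial configuration, possibly empty.

\begin{thm}\label{t:typ}
Given $\Delta$ and $\mathcal K$, there are $c,c_1,C,C_0>0$ such that the following holds for large $n$. Let the gap be $\delta\ge0$, and suppose
\[
1/n\le\eps\le(\log n)^{-C_0},\qquad 0\le t\le\eps\le t+c_1\delta .
\]
With probability at least $1-n^{-5}$ over $B\sim N(0,tI_E)$, for every $\sigma\in\{0,1\}^V$ and under every pinning of $\mu_{t,\,t\nabla\sigma+B}$, the vector $\nabla x$ is $(1+\eps^c)/\eps$-subgaussian and $F$ is $C/\eps$-subgaussian.
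\end{thm}

The difficulty is that the noise creates fields of size $\sqrt t$. They can push individual vertices out of the uniqueness region, while the contraction we must detect has size only $t$.

\section{Preliminaries}

Fix $\Delta$ and $\mathcal K$, and assume $\delta\ge0$. The letters $c,C$ denote positive constants that depend only on $\Delta$ and $\mathcal K$ and may change from line to line. We assume that $n$ is large.

\subsubsection*{Entropy and mixing time}
Let $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$, and let $\Ent_vf$ be the entropy conditional on all spins except $x_v$. We say $\mu$ satisfies \emph{approximate tensorization} with constant $A$ if $\Ent_\mu f\le A\sum_v\mu(\Ent_vf)$ for all $f>0$. Since $\log(1/\mu_{\min})=O(n)$, this implies mixing time $O(An\log n)$; see \cite{CLV21}.

\begin{thm}[\cite{CLV21}]\label{t:clv}
Let $\nu$ be the Gibbs distribution of a $2$-spin system with $\gamma>0$ and vertex-dependent fields on a graph of maximum degree at most $\Delta$. Suppose that under every pinning all nonzero one-vertex marginals are at least $1/S$ and $\Cov(x)\preceq SI$. Then $\nu$ satisfies approximate tensorization with a constant depending only on $\Delta$ and $S$.
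\end{thm}

\subsubsection*{The tree recursion}
For log marginal ratios, the recursion is $y=\log\lambda+\sum_{i=1}^d\phi(y_i)$, where $\phi(y)=\log\frac{\beta e^y+1}{e^y+\gamma}$. Put $h=-\phi'$, $g=\log h$ and $\psi=\sqrt h$. An antiderivative $\Psi$ of $\psi$ is the potential of \cite{LLY13,CLV20}. With $p_0=\frac{e^y}{e^y+\gamma}$ and $p_1=\frac{\beta e^y}{\beta e^y+1}$,
\[
h=p_0-p_1,\qquad g'=1-p_0-p_1,\qquad -g''=p_0(1-p_0)+p_1(1-p_1)>0 .
\]
Let $h_d,\alpha_d,b_d$ be the values of $h,g',-g''$ at $y_d^*=\log R_d^*$, and set $y_0^*=\log\lambda$. Then
\begin{equation}\label{e:id}
dh_d=1-\delta_d,\qquad 2b_d+\alpha_d^2=1-h_d^2 .
\end{equation}
A spin with log ratio $y_d^*+\phi(y_d^*)$ has odds $p_0:(1-p_1)$, so its variance is $\Sigma_d=\frac14\big(1-\alpha_d^2/(1+h_d)^2\big)$. Define
\begin{equation}\label{e:M}
M_d=2(d+1)^2h_d\Sigma_d=\frac{(d+1)^2}{2d}-\frac{d\alpha_d^2}2+O(\delta_d).
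\end{equation}
By compactness, $h_d,b_d,M_d\in[c,C]$ and $\delta_1\ge c$. Choose $c_1$ so that $c_1M_d\le1/2$ for all $d$.

To \emph{soften by $s$} is to multiply $\mu(x)$ by $e^{-s|\nabla x|^2}$. This replaces $(\beta,\gamma)$ by $(\beta e^s,\gamma e^s)$. Fix a small $s_0>0$, and enlarge $\mathcal K$ to contain all softenings of the original triples by at most $2s_0$. Direct differentiation gives
\begin{equation}\label{e:soft}
\partial_s\phi=-g',\qquad\partial_sh=g'',\qquad
\partial_s\delta_d=d\Big(b_d+\frac{dh_d\alpha_d^2}{1+dh_d}\Big)\ge c .
\end{equation}

\subsubsection*{Perturbations}
A \emph{$\kappa$-perturbation} of a distribution is obtained by reweighting it by $e^{a\cdot F(x)}$, with $\|a\|_\infty\le\kappa\le1$, and then pinning. Unless stated otherwise, the distribution perturbed is $\mu$. Under a perturbation of $\mu$, each local event has probability $0$ or at least $c$.

\subsubsection*{Self-avoiding walk trees and influences}
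Let $\nu$ be a $\kappa$-perturbation and $r$ an unpinned vertex. The \emph{nodes} of the tree $T_r$ are the non-backtracking walks from $r$, stopped on reaching a pinned or previously visited vertex. Each node is a copy of its last vertex, and we evaluate functions of vertices on nodes accordingly. Write $d(z)$ for the degree of that vertex minus one. Stopped nodes are \emph{fixed} to spins by Weitz's rule.

Let $y_z$ be the log marginal ratio of $z$ in its subtree. Weitz's theorem \cite{Wei06}, which allows vertex- and edge-dependent weights, says that $y_r$ is the log marginal ratio of $r$ under $\nu$. At an unfixed node $v$ with children $i$,
\[
y_v=\log\lambda+a_v+\sum_i\phi_{vi}(y_i),\qquad\phi_{vi}=\phi+O(\kappa),\quad\phi_{vi}'=-(1+O(\kappa))h .
\]
A node is \emph{live} if $y_z$ is finite. The values at live nodes lie in a fixed compact interval. An unfixed node fails to be live only if $\beta=0$ and it has a child fixed to $1$.

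For a live non-root node $v$ and a live child $i$, define
\[
w_{vi}=\frac{\psi(y_v)\,|\phi'_{vi}(y_i)|}{\psi(y_i)},\qquad
\hat w_{vi}=\psi\Big(\log\lambda+\sum_j\phi(y_j)\Big)\psi(y_i).
\]
Set both to zero if $v$ or $i$ is not live. Then $w_{vi}=(1+O(\kappa))\hat w_{vi}$. Let $w(v\to z)$ and $\hat w(v\to z)$ be the products along the path from $v$ down to $z$. Differentiating Weitz's identity in $a_v$, as in \cite{CLV20}, gives for $v\ne r$
\begin{equation}\label{e:inf}
|\Cov_\nu(x_r,x_v)|\le\Var_\nu(x_r)\sum_{i\text{ live child of }r}\frac{|\phi'_{ri}(y_i)|}{\psi(y_i)}\sum_{z\text{ live copy of }v}w(i\to z)\,\psi(y_z).
\end{equation}

\begin{lem}\label{l:schur}
Let $S\ge1$, and let $\Omega:V\to\R$ change by at most $1$ across each edge. Suppose $\sum_zw(i\to z)e^{\Omega_z-\Omega_i}\le S$ for every pinning of $\nu$, every root, and every live child $i$ of the root. Then $\Cov_\nu(F)\preceq CS\cdot I$.
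\end{lem}
\begin{proof}
The covariance of local events $A,A'$ is $\partial\nu(A)/\partial a_{A'}$. Write $\nu(A)$ as a product of at most two one-vertex marginals under pinnings. In each of the corresponding trees, $a_{A'}$ enters the recursion only at copies of the vertices of $A'$, with bounded derivative. As in \eqref{e:inf}, the row sums of $|\Cov_\nu(F)|$, weighted by $e^\Omega$, are therefore at most $CS$. Weighted row sums bound the spectral radius.
\end{proof}

\section{Proof outline for main results}

\subsubsection*{Step 1: Subgaussian posteriors lose entropy slowly.}
Draw $\sigma\sim\mu$. We use two kinds of observation. The \emph{Gaussian observation} reveals $t\nabla\sigma+B_t$ for a Brownian motion $B_t$. In the \emph{edge observation} of \cite{CJMYZ}, each edge event $A$ has a rate-one Poisson clock, and $A$ is announced if its clock rings and $\sigma\in A$. Running the edge observation for time $s$ softens the posterior by $s$ and pins the announced edges. The next lemma is the entropic stability argument of \cite{CE22}.

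\begin{lem}\label{l:loss}
Fix $f>0$ and let $\nu$ be the current posterior. During either observation, $\E\Ent_\nu f$ decreases at a rate $\E\,\mathcal L(\nu)$, where $\mathcal L(\nu)\le Cn\Ent_\nu f$. Moreover:
\begin{enumerate}
\item[(a)] in the Gaussian case, $\mathcal L(\nu)\le S\Ent_\nu f$ if $\nabla x$ is $S$-subgaussian under $\nu$;
\item[(b)] in the edge case, $\mathcal L(\nu)\le CS\Ent_\nu f$ if $\nu$ is a $1$-perturbation of a system in $\mathcal K$ and $F$ is $S$-subgaussian under $\nu$.
\end{enumerate}
\end{lem}

\subsubsection*{Step 2: Worst-case bounds handle the beginning and the end.}
\begin{lem}\label{l:worst}
(a) Under every pinning of $\mu$, $F$ is $C\sqrt n$-subgaussian.
(b) If $\delta>0$, then under every $c\delta$-perturbation of $\mu$, $F$ is $C/\delta$-subgaussian.
\end{lem}
Part (a) comes from the response of marginals to small fields. Pei \cite{Pei} used this route to square-root bounds for Ising ferromagnets, and Ju, Liu and Yin \cite{JLY} used it for the hardcore model.

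\subsubsection*{Step 3: Adapt the potential to the noise.}
In the setting of Theorem~\ref{t:typ}, define
\begin{equation}\label{e:scales}
\ell=\Big\lfloor\tfrac1{100}\log_\Delta\tfrac1\eps\Big\rfloor,\qquad\eta=2^{-\ell/2},\qquad K=\lceil\eps^{-1/10}\rceil,\qquad\kappa=\eps^{2/5}.
\end{equation}
Thus $\eps^{1/200}\le\eta\le\eps^c$. From now on $\tO$ hides powers of $\log n$ that do not depend on $C_0$. We choose $C_0$ last, so these factors are absorbed by each of the finitely many positive powers of $\eps$ that occur.

A non-root node is a \emph{defect} if it is not live, or its degree in $G$ is at most $2$, or its degree in $G$ differs from its parent's. A \emph{uniform descent} repeatedly moves to a uniformly random child. Let $D_v(k)$ be the probability that a uniform descent from $v$ steps onto a defect within $k$ steps, with $D_v(k)=1$ if $v$ has no children. A live non-root node $v$ is \emph{smooth} if $D_v(2K)<\Delta^{-10\ell}$, and \emph{rough} otherwise.

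\begin{lem}\label{l:pot}
With probability at least $1-n^{-5}$, we have $\|B\|_\infty=\tO(\sqrt\eps)$, and there is $\Omega:V\to\R$, changing by at most $\kappa$ across each edge, with the following property. Let $\sigma$ be arbitrary and let $\nu$ be an $\eps^{11/10}$-perturbation of $\mu_{t,\,t\nabla\sigma+B}$. In each tree $T_r$ of $\nu$ there are numbers $U_z$ on the live non-root nodes such that $|U_z-\Omega_z|\le\kappa$ and
\[
\sum_iw_{vi}\,e^{U_i-U_v}\le1-(1-\eps^c)M_{d(v)}\,\eps\qquad\text{for every smooth node }v.
\]
\end{lem}
Every such $\nu$ is a $\kappa$-perturbation of $\mu$, and $w$ is defined accordingly.

\subsubsection*{Step 4: Sum the influences without losing a constant.}
Rough nodes contract much faster than rate $\eps$, so smooth nodes carry almost all the influence. The constant $M_d$ cancels the factor contributed by the root.
\begin{lem}\label{l:cov}
On the event of Lemma~\ref{l:pot}, every $\nu$ considered there satisfies $\Cov_\nu(\nabla x)\preceq\frac{1+\eps^c}\eps I$ and $\Cov_\nu(F)\preceq\frac C\eps I$.
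\end{lem}

Section~\ref{s:contr} proves Lemma~\ref{l:worst} and treats defects. Section~\ref{s:pot} proves Lemma~\ref{l:pot}. Section~\ref{s:inf} proves Lemma~\ref{l:cov} and Theorem~\ref{t:typ}, and Section~\ref{s:low} proves the lower bound. Appendix~\ref{s:main} proves Lemma~\ref{l:loss} and completes the main theorems.

\section{Strict contraction and its consequences}\label{s:contr}

We need the contraction inequality of \cite{LLY13} with a quadratic remainder. The second inequality below is of the type used in \cite{SSSY17}.

\begin{lem}\label{l:strict}
Let $1\le d<\Delta$. Let $y_1,\dots,y_d\in[-\infty,\infty]$ be such that $y=\log\lambda+\sum_i\phi(y_i)$ is finite. Put $\hat w_i=\psi(y)\psi(y_i)$ and $\dev=\min\{1,\max_i|y_i-y_d^*|\}$. Then
\[
\sum_i\hat w_i\le1-c(\delta_d+\dev^2),\qquad\frac1d\sum_i(d\hat w_i)^{1+c}\le1 .
\]
\end{lem}
\begin{proof}
Put $z_i=\phi(y_i)$. Then $h(y_i)=H(z_i)$, where
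\[
H(z)=\frac{1+\beta\gamma-\gamma e^z-\beta e^{-z}}{1-\beta\gamma},\qquad H''<0 .
\]
Let $\Xi=\sum_i\hat w_i$. The function $\log\Xi=\frac12g(\log\lambda+\sum_i z_i)+\log\sum_i\sqrt{H(z_i)}$ is concave in $(z_i)$. It is strongly concave within a fixed distance $r_0$ of the point where all $y_i=y_d^*$. At that point $\Xi=1-\delta_d$, and each partial derivative of $\log\Xi$ equals $\frac{\alpha_d}2(1-\frac1{dh_d})=O(\delta_d)$. Hence at distance $r\le r_0$ we have $\log\Xi\le-\delta_d+C\delta_dr-cr^2$. If $\delta_d$ is below a small constant, concavity extends the bound at $r_0$ to all larger distances. Since $\min\{r,r_0\}\ge c\dev$, the first inequality follows in this case.

For larger $\delta_d$ it suffices to show $\Xi^2\le1-\delta_d$, as in \cite{LLY13}. By symmetry and concavity, $\Xi$ is maximized where all $y_i$ equal some finite $y'$. Stationarity gives $g'(y')=dh(y')g'(y)$. The point $y_d^*$ lies between $y'$ and $y$. If both derivatives vanish, then $y=y'=y_d^*$ and we are done. Otherwise they have the same sign, so $h$ is monotone between $y'$ and $y$, and is larger where $|g'|$ is smaller. If $|g'(y')|>|g'(y)|$, then $1<dh(y')\le dh_d$, which is impossible. So $dh(y')\le1$ and $h(y)\le h_d$. This gives $\Xi^2=d^2h(y')h(y)\le1-\delta_d$.

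Finally, $|d\hat w_i-1|\le C(\delta_d+\dev)$, and $x^{1+c}\le1+(1+c)(x-1)+c(x-1)^2$ for $x\ge0$ and $c\le1$. So for small $c$ the second inequality follows from the first.
\end{proof}

Let $\mathcal S$ be a set of descendants of a live non-root node $v$, none an ancestor of another. Let $\pi(\mathcal S)$ be the probability that a uniform descent from $v$ reaches $\mathcal S$. Iterating the second inequality and applying H\"older's inequality gives
\begin{equation}\label{e:holder}
\sum_{z\in\mathcal S}\hat w(v\to z)\le\pi(\mathcal S)^c .
\end{equation}

\begin{lem}\label{l:resp}
For any $\kappa\le1$, two $\kappa$-perturbations with the same pinning satisfy $|\nu(A)-\nu'(A)|\le C\kappa^{1/3}$ for every local event $A$.
\end{lem}
\begin{proof}
The two trees have the same live nodes. At a live non-root node $v$, let $E_v=|\Psi(y_v)-\Psi(y_v')|$, and let $E$ be the maximum of $E_i$ over live children (zero if there are none). Interpolate the children linearly in the coordinates $\Psi$. The partial derivatives of the unperturbed recursion in these coordinates have absolute values $\hat w_i$. On at least half of the segment, $\dev\ge cE$. By Lemma~\ref{l:strict},
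\begin{equation}\label{e:cubic}
E_v\le E-cE^3+C\kappa .
\end{equation}
For small $c$, the right side is increasing on the bounded range of $E$. Induction from the leaves gives $E_v\le C\kappa^{1/3}$. The recursion at the root is Lipschitz, and $\nu(A)$ is a product of at most two marginals under pinnings.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:worst}]
(a) Let $X_k$ be a centered signed sum of $k$ distinct coordinates of $F$. By Lemma~\ref{l:resp}, $|\frac{d}{d\theta}\log\E e^{\theta X_k}|\le Ck|\theta|^{1/3}$; for $|\theta|>1$ this is trivial. So $\log\E\exp(\theta X_k/k^{3/4})\le C|\theta|^{4/3}$. The left side is therefore at most $C\theta^2$: directly for $|\theta|\ge1$, and by Taylor expansion and $\E X_k=0$ for $|\theta|\le1$. Thus $X_k$ is $Ck^{3/2}$-subgaussian.

By H\"older's inequality, the square root of the subgaussian constant is subadditive. Order the $O(n)$ coordinates so that $|a_1|\ge|a_2|\ge\cdots$. Then $a\cdot(F-\E F)=\sum_k(|a_k|-|a_{k+1}|)X_k$ for suitable signed sums $X_k$, and
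\[
\sum_k(|a_k|-|a_{k+1}|)k^{3/4}\le\sum_k|a_k|k^{-1/4}\le Cn^{1/4}|a| .
\]

(b) For small $c$, every $2c\delta$-perturbation has $\sum_iw_{vi}\le1-c\delta$ by Lemma~\ref{l:strict}. By Lemma~\ref{l:schur} it has $\Cov(F)\preceq(C/\delta)I$. This bounds the Hessian of the log moment generating function for $\|a\|_\infty\le c\delta$. Each coordinate with $|a_A|>c\delta$ contributes at most $|a_A|\le a_A^2/(c\delta)$ deterministically.
\end{proof}

We return to the scales \eqref{e:scales} and consider a $\kappa$-perturbation. An unpinned vertex $r$ is \emph{clean} if the root of $T_r$ has $D_r(K+1)\le\eta/\Delta$. A directed edge $(p,v)$ of $G$ is \emph{tree-like} if $d(v)\ge2$ and its non-backtracking continuations of at most $4\ell$ steps end at distinct vertices, all different from $p$ and all of the same degree as $v$. Each non-root node has a directed edge, namely the last step of its walk.

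\begin{lem}\label{l:def}
Let $v$ be a live non-root node of $T_r$.
\begin{enumerate}
\item[(a)] If $D_v(K)\le\eta$, then $|y_v-y^*_{d(v)}|\le\eps^c$.
\item[(b)] If $v$ is rough, then $\sum_zw(v\to z)\le1-c\eps^{1/10}$, where $z$ ranges over descendants at distance $2K+1$.
\item[(c)] If $v$ is smooth, then its directed edge is tree-like, and each descendant at distance $\ell$ is a copy of a clean vertex.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $d=d(v)$. Cut each descent from $v$ at its first node of depth less than $K$ that has a defect child, or else at depth $K$. The cut nodes of the first kind form a set $\mathcal S$ of live nodes with $\pi(\mathcal S)\le\Delta\eta$. Every node above the cut has $d$ live children. Move the values on $\mathcal S$ linearly to $y_d^*$. Inequality \eqref{e:holder} holds throughout this motion, so $y_v$ changes by at most $C(1+C\kappa)^K(\Delta\eta)^c$. Now compare with the constant solution $y_d^*$ of the unperturbed recursion. Applying \eqref{e:cubic} over $K$ levels bounds the remaining difference by $C(K^{-1/2}+\kappa^{1/3})$.

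(b) Assume $v$ has children, since otherwise the claim is trivial. View $\hat w$ as the transition kernel of a killed walk from $v$. By Lemma~\ref{l:strict}, the killing probability at $z$ is at least $c(\delta_{d(z)}+\dev_z^2)$, and it is $1$ at a leaf.

If $z$ is a live defect with live parent $p$, then the killing probability is at least $c$ at $z$ or at $p$. This is clear if $d(z)\le1$. Otherwise $d(z)\ne d(p)$. If both killing probabilities were small, $h(y_z)$ would be close to both $1/d(p)$ and $1/d(z)$, which is impossible.

Let $k$ be the probability of being killed within $2K+1$ steps. Charge each first defect to itself or to its parent. This shows that the walk reaches a live defect within $2K$ steps with probability at most $Ck$. By \eqref{e:holder}, it makes $2K$ steps without meeting a defect with probability at most $(1-D_v(2K))^c$. Hence $k\ge cD_v(2K)\ge c\eps^{1/10}$. Replacing $\hat w$ by $w$ costs a factor $1+O(K\kappa)=1+O(\eps^{3/10})$.

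(c) There is no defect within depth $10\ell$ below $v$. Suppose two descents of length at most $4\ell$ end at the same vertex. Follow one until it first rejoins the other, and return along the other. This closes a cycle within $8\ell$ steps, which is impossible. So the edge is tree-like.

Let $v=v_\ell,v_{\ell-1},\dots,v_0$ be a descent, and consider the tree $T_{v_0}$. Call a defect \emph{plain} if it is fixed or fails a degree condition. Every other defect has a fixed child. So it suffices to show that a uniform descent in $T_{v_0}$ meets a plain defect within $K+2$ steps with probability at most $\eta/\Delta^2$.

The descent follows $v_0,\dots,v_\ell$ with probability at most $2^{-\ell}$. Otherwise it leaves this path at some $v_j$ with $j<\ell$, and continues along $z_1,\dots,z_m$, where $z_m$ is its first plain defect. Associate with it the non-backtracking walk $v_\ell,\dots,v_j,z_1,\dots,z_m$. If $z_m=v_i$ with $i<j$, extend this walk by $v_{i+1},\dots,v_j$. The associated walk meets a defect of $T_r$ within $2K$ steps. As a non-backtracking random walk in $G$, it has at least $\Delta^{-2\ell}$ times the probability of the original. For each fixed $j$ the associated events are disjoint. The total probability is thus at most $2^{-\ell}+\ell\Delta^{2\ell}\Delta^{-10\ell}\le\eta/\Delta^2$.
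\end{proof}

\section{Verifying a good potential under noise}\label{s:pot}

We now prove Lemma~\ref{l:pot}. Let $L=\nabla^{\mathsf T}\nabla$ be the graph Laplacian, and let $W=\nabla^{\mathsf T}B$, so that $\E WW^{\mathsf T}=tL$. The posterior is $\mu$ softened by $t/2$, with additional vertex fields $W+tL\sigma$. In this section $\E$ and $\|\cdot\|_2$ refer to the noise. We remove the fluctuating terms with correctors, that is, approximate solutions of Poisson equations, in the spirit of \cite{KV86}.

\subsection{The correctors}

For a function $Z$ on directed edges, let $(PZ)(p,v)$ be the average of $Z(v,i)$ over neighbors $i\ne p$ of $v$, or zero if there are none. Write $\cov(Z,Z')=P(ZZ')-(PZ)(PZ')$ and $\var Z=\cov(Z,Z)$. A function on vertices is evaluated on $(p,v)$ at $v$. On $(p,v)$ we write $d=d(v)$, $\alpha=\alpha_d$ and $b=b_d$, with $\alpha=b=0$ if $d\le1$.

For $d\ge2$, let $\Gamma^{(d)}$ be the inverse of the principal submatrix of $L+\eps I$ on the vertices of degree $d+1$, padded with zeros. Put
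\[
u^{(d)}=\Gamma^{(d)}W,\qquad\bar u=\sum_{d\ge2}\tfrac{\alpha_d}2(d-1)u^{(d)} .
\]
We drop the superscript when $d=d(v)$. Define
\begin{align*}
\zeta&=\sum_{j=0}^{\ell-1}(-P)^jW, &
\chi&=\sum_{j=0}^{\ell-1}(-P)^j\Big(\frac{b+\alpha^2}2P\zeta-\frac b2\zeta\Big),\\
X(p,v)&=\frac\alpha2(du_v-u_p), &
Q&=-\frac b4\zeta^2-\frac{b+\alpha^2}4P(\zeta^2)+\frac12\var\Big(\frac\alpha2\zeta+X\Big),
\end{align*}
and $R=\sum_{j=0}^{\ell-1}P^j(Q-\E Q)$. Here $\zeta$ is the linear response of the recursion to nearby noise. The correctors $X$ and $R$ will remove the fluctuations that are linear and quadratic in the noise. The corrector $\chi$ will remove the interaction between the noise and the rest of the tree.

\begin{lem}\label{l:noise}
With probability at least $1-n^{-5}$, $\|B\|_\infty=\tO(\sqrt\eps)$ and the following hold.
\begin{enumerate}
\item[(a)] On every directed edge $(p,v)$, we have $R=\tO(\eps)$, and each of
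\[
\zeta,\quad\chi,\quad X-\bar u_v,\quad\bar u_v-\bar u_p,\quad\E X^2-\E\bar u_v^2,\quad\E\bar u_v^2-\E\bar u_p^2
\]
is $\tO(\sqrt\eps)$.
\item[(b)] On every tree-like edge, $\E X^2$ varies by $O(\eta\sqrt\eps)$ over the one-step continuations, and
\begin{align}
\zeta+P\zeta&=W+\tO(\eta\sqrt\eps),\label{e:zeta}\\
\chi+P\chi&=\tfrac{b+\alpha^2}2P\zeta-\tfrac b2\zeta+\tO(\eta\sqrt\eps),\label{e:chi}\\
X-PX&=\tfrac\alpha2W+\tO(\eta\eps),\label{e:X}\\
Q+(P-1)\big(R-\tfrac12\E X^2\big)&=\Big(\frac{d\alpha^2}2-\frac{1-h_d^2}4\cdot\frac{d(d+3)}{d-1}\Big)t+\tO(\eta\eps).\label{e:Q}
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
A centered polynomial of degree at most two in Gaussian variables exceeds $C\log n$ times its $L^2$ norm with probability at most $n^{-7}$. We apply this to $O(n)$ variables, so it suffices to prove the bounds in $L^2$.

\emph{Part (a).} We have $\Gamma L\Gamma=\Gamma-\eps\Gamma^2\preceq\Gamma$. Consequently
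\begin{equation}\label{e:green}
\|u_v\|_2^2\le\eps\Gamma_{vv}\le1,\qquad\|\nabla\Gamma\nabla^{\mathsf T}\|\le1,\qquad\Cov(\nabla u)\preceq tI .
\end{equation}
Since $X=\bar u_v+\frac\alpha2(u_v-u_p)$, the claims about $X$ and $\bar u$ follow. The claims about $\zeta$, $\chi$ and $R$ then follow from the triangle inequality and $\ell\le\log n$.

\emph{The linear identities.} Fix a tree-like edge $(p,v)$. For $j\le2\ell$ we have $\|P^jW\|_2^2=(d+1)d^{-j}t$. Telescoping gives \eqref{e:zeta} and \eqref{e:chi}.

Let $z$ lie within depth $2\ell$ below $v$, and let $f\in\R^V$. Comparing the averages of $f$ on successive levels below $z$ gives $|f_z|\le d^{-\ell/2}|f|+C|\nabla f|$. Now $\Gamma_{zz}$ is the supremum of $f_z^2/(|\nabla f|^2+\eps|f|^2)$ over $f$ supported on the vertices of degree $d+1$. Hence
\begin{equation}\label{e:small}
\eps\Gamma_{zz}\le C(d^{-\ell}+\eps)\le C\eta^2 .
\end{equation}
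So $\|X\|_2=O(\eta)$ on the edge and on its continuations. Differences of $X$ between these edges have norm $O(\sqrt\eps)$, which proves the claim about $\E X^2$. Also
\begin{equation}\label{e:poisson}
X-PX=\tfrac\alpha2(Lu)_v=\tfrac\alpha2(W_v-\eps u_v),
\end{equation}
which gives \eqref{e:X}.

\emph{Concentration of $Q$.} We have $Q+(P-1)R=\E Q+P^\ell(Q-\E Q)$. The variable $d^\ell P^\ell Q$ is a quadratic form of bounded operator norm in $O(d^\ell)$ Gaussian variables: the values of $\zeta$ at depths $\ell$ and $\ell+1$, and of $\nabla u$ at depth $\ell+1$. Values of $\zeta$ at a common depth use disjoint sets of edges, so they are independent. Each has variance $O(t)$, as computed below. Together with \eqref{e:green}, this shows that the joint covariance has norm $O(t)$. Hence $\|P^\ell(Q-\E Q)\|_2=O(d^{-\ell/2}t)=O(\eta\eps)$.

\emph{The mean of $Q$.} Write $\approx$ for equality up to $\tO(\eta\eps)$. The coefficient of $W$ at depth $j<\ell$ in $\zeta$ is $(-1/d)^j$, and $\E\zeta^2/t$ is the Dirichlet energy of these coefficients. Thus
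\[
\E\zeta^2\approx t\Big(1+\sum_{j\ge0}d^{j+1}d^{-2j}(1+1/d)^2\Big)=\frac{d(d+3)}{d-1}\,t .
\]
The same holds on the continuations, and independence gives $\E\var\zeta\approx(d+3)t$.

For $z$ as in \eqref{e:small} and any vertex $z'$,
\[
\E[W_zu_{z'}]=t(\mathbf 1_{z=z'}-\eps\Gamma_{zz'})=t\mathbf 1_{z=z'}+O(\eta\eps),
\]
since $|\Gamma_{zz'}|^2\le\Gamma_{zz}\Gamma_{z'z'}$. The coefficients of $W$ in $\zeta$ have total absolute value $\ell$. So for continuations $i,i'$ we have $\E[\zeta(v,i)u_{i'}]\approx t\mathbf 1_{i=i'}$, and therefore
\[
\E\cov(\zeta,X)\approx\tfrac{\alpha d}2\big(1-\tfrac1d\big)t=\tfrac\alpha2(d-1)t .
\]
Likewise $\E[XW_v]\approx\frac\alpha2dt$, while $\E W_v^2=(d+1)t$. Substituting \eqref{e:poisson} into $\var X=P(X^2)-(PX)^2$ gives
\[
\E\var X\approx(P-1)\E X^2+\tfrac{\alpha^2}2dt-\tfrac{\alpha^2}4(d+1)t=(P-1)\E X^2+\tfrac{\alpha^2}4(d-1)t .
\]
Adding the three terms,
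\[
\tfrac12\E\var\big(\tfrac\alpha2\zeta+X\big)-\tfrac12(P-1)\E X^2\approx\tfrac{\alpha^2}8\big[(d+3)+2(d-1)+(d-1)\big]t=\tfrac{d\alpha^2}2t .
\]
The other two terms of $Q$ contribute $-\frac{2b+\alpha^2}4\cdot\frac{d(d+3)}{d-1}t$. With \eqref{e:id}, this proves \eqref{e:Q}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:pot}}

Work on the event of Lemma~\ref{l:noise}. The rest of the argument is deterministic. For a live non-root node $z$, write
\[
\rho_z=y_z-y^*_{d(z)}=\zeta_z+\xi_z,
\]
where functions of directed edges are evaluated on the edge of $z$. The remainder $\xi_z$ is bounded, but it may depend on the noise in any way. Let
\[
\tau=\eta^{-1/2}\sqrt\eps,\qquad\xi_*=\eta^{-1/4}\sqrt\eps,\qquad q(\xi)=\tau\sqrt{\xi^2+\xi_*^2}.
\]
For a node $z$ with parent $p$, define
\[
U_z=X_z-\tfrac12\E X_z^2+\tfrac{\alpha t}2(d\sigma_z-\sigma_p)+R_z+\chi_z\xi_z-q(\xi_z).
\]
Let $\Omega=\bar u-\frac12\E\bar u^2$. The required bounds on $U-\Omega$ and on the increments of $\Omega$ follow from Lemma~\ref{l:noise}(a).

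Fix a smooth node $v$, and write $\av\cdot$ for the average over its $d$ children. On functions of directed edges this average is $P$, and $\var$ and $\cov$ are taken with respect to it. By Lemma~\ref{l:def}, the edge of $v$ is tree-like, and $|\rho|,|\xi|\le\eps^c$ at $v$ and its children. Call a quantity \emph{negligible} if its absolute value is at most
\[
\eps^c\big(\eps+\delta_d+\av{\xi^2}\big).
\]
Write $\doteq$ for equality up to negligible terms. Terms of order $|\rho|^3$, $t|\rho|$, $\delta_d|\rho|$, $\delta_dt$ and $\eps^{11/10}$ are negligible.

\emph{Expansion.} We have $\phi''(y_d^*)=-\alpha h_d$. Taylor's theorem, with \eqref{e:id} and \eqref{e:soft}, gives
\begin{align}
\rho_v&\doteq W_v+t(L\sigma)_v-\tfrac{d\alpha}2t-\av\rho-\tfrac\alpha2\av{\rho^2},\label{e:rec}\\
\log(dw_{vi})&\doteq\log(1-\delta_d)-\tfrac{db}2t+\tfrac\alpha2(\rho_v+\rho_i)-\tfrac b4(\rho_v^2+\rho_i^2).\label{e:logw}
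\end{align}
By \eqref{e:rec} and \eqref{e:zeta},
\begin{equation}\label{e:res}
\xi_v+\av\xi=\tO(\eta\sqrt\eps)+O(\delta_d+\av{\xi^2}),\qquad\text{so}\qquad\tau\,|\xi_v+\av\xi|\doteq0 .
\end{equation}

Let $\Theta_i=\log(dw_{vi})+U_i-U_v$. We must bound $\log\av{e^\Theta}$. Up to a term independent of $i$, Lemma~\ref{l:noise} shows that $\Theta_i$ equals $\frac\alpha2\rho_i+X_i$ with error at most $\eps^c(\sqrt\eps+\max_j|\xi_j|)$. The oscillation of $\frac\alpha2\rho_i+X_i$ is $\tO(\sqrt\eps)+O(\max_j|\xi_j|)$. Hence
\[
\log\av{e^\Theta}\doteq\av\Theta+\tfrac12\var\big(\tfrac\alpha2\rho+X\big).
\]
Average \eqref{e:logw}, substitute \eqref{e:rec} for $\rho_v+\av\rho$, and use \eqref{e:id}:
\begin{equation}\label{e:main}
\begin{split}
\log\av{e^\Theta}\doteq{}&\log(1-\delta_d)-\tfrac d4(1-h_d^2)t+\tfrac\alpha2\big(W_v+t(L\sigma)_v\big)+\av U-U_v\\
&-\tfrac b4\rho_v^2-\tfrac{b+\alpha^2}4\av{\rho^2}+\tfrac12\var\big(\tfrac\alpha2\rho+X\big).
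\end{split}
\end{equation}
We substitute $\rho=\zeta+\xi$ in the second line and treat the resulting terms in four groups.

\emph{Linear terms.} By \eqref{e:X}, the term $X$ of $U$ cancels $\frac\alpha2W_v$ up to a negligible error. The term of $U$ containing $\sigma$ cancels $\frac\alpha2t(L\sigma)_v$ exactly, by the first identity in \eqref{e:poisson} with $\sigma$ in place of $u$. This is why we observe a gradient: the bound no longer depends on $\sigma$.

\emph{Terms quadratic in the noise.} These sum to $Q$. Add the contribution of $R-\frac12\E X^2$ and the term $-\frac d4(1-h_d^2)t$. By \eqref{e:Q}, the total is
\[
\doteq\Big(\frac{d\alpha^2}2-\frac{1-h_d^2}4\cdot\frac{2d(d+1)}{d-1}\Big)t
\doteq\Big(\frac{d\alpha^2}2-\frac{(d+1)^2}{2d}\Big)t\doteq-M_dt .
\]
Here we used $h_d=1/d+O(\delta_d)$ and \eqref{e:M}.

\emph{Terms quadratic in $\xi$.} These are
\[
-\tfrac b4\xi_v^2-\tfrac{b+\alpha^2}4\av{\xi^2}+\tfrac{\alpha^2}8\var\xi\le-\tfrac b4\av{\xi^2}.
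\]

\emph{Mixed terms.} Including the contribution of $\chi\xi$, these are
\[
-\tfrac b2\zeta_v\xi_v-\tfrac{b+\alpha^2}2\av{\zeta\xi}+\tfrac\alpha2\cov\big(\xi,\tfrac\alpha2\zeta+X\big)+\av{\chi\xi}-\chi_v\xi_v .
\]
By \eqref{e:res} we may replace $\xi_v$ by $-\av\xi$. Write each average of a product as a product of averages plus a covariance. By \eqref{e:chi}, the coefficient of $\av\xi$ is $\tO(\eta\sqrt\eps)$, so that term is negligible. The covariances total at most $\tO(\sqrt\eps)\sqrt{\var\xi}$.

We absorb this last error with the contribution $q(\xi_v)-\av{q(\xi)}$ of $q$. Since $q$ is even and $\tau$-Lipschitz, \eqref{e:res} shows that this contribution is $\doteq q(\av\xi)-\av{q(\xi)}$, which is nonpositive by convexity. There are two cases.
\begin{itemize}
\item Suppose all $|\xi_i|\le\xi_*$. On this range $q''\ge c\eta^{-1/4}$, so the sum is at most $\tO(\sqrt\eps)\sqrt{\var\xi}-c\eta^{-1/4}\var\xi\le\tO(\eta^{1/4}\eps)$.
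\item Otherwise $\sqrt\eps\le\eta^{1/4}\max_i|\xi_i|$, and the error is already $\tO(\eta^{1/4})\av{\xi^2}$.
\end{itemize}
Both bounds are negligible.

Collecting the four groups in \eqref{e:main},
\[
\log\av{e^\Theta}\le-\delta_d-M_dt-\tfrac b4\av{\xi^2}+\eps^c\big(\eps+\delta_d+\av{\xi^2}\big)\le-\tfrac12\delta_d-M_dt+\eps^{1+c}.
\]
Finally, $\frac12\delta_d+M_dt\ge M_d(t+c_1\delta)\ge M_d\eps$. Since $\av{e^\Theta}=\sum_iw_{vi}e^{U_i-U_v}$, the lemma follows.\qed

\section{Influence bound under noise}\label{s:inf}

\begin{proof}[Proof of Lemma~\ref{l:cov}]
Fix a root $r$ and a live child $i$. Give each live node $z$ below $i$, including $i$, the mass $m(z)=w(i\to z)e^{U_z-U_i}$. One step increases mass by a factor of at most $1+C\kappa$. So for each $k\le2K+1$, the descendants of $z$ at distance $k$ have total mass at most $2m(z)$.

Explore the subtree from $i$ as follows. From a smooth node, pass to its children. From a rough node, pass to its descendants at distance $2K+1$. At a smooth node $z$, a fraction at least $(1-\eps^c)M_{d(z)}\eps$ of the mass is lost, by Lemma~\ref{l:pot}. At a rough node a fraction at least $c\eps^{1/10}$ is lost, by Lemma~\ref{l:def}(b) and because $U$ changes by only $O(K\kappa)$. The losses sum to at most $1$. So the visited rough nodes have mass $O(\eps^{-1/10})$, and the skipped nodes have mass $O(K\eps^{-1/10})$. Therefore
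\begin{equation}\label{e:mass}
\sum_{z\text{ smooth}}M_{d(z)}m(z)\le\frac{1+\eps^c}\eps,\qquad\sum_{z\text{ rough}}m(z)\le C\eps^{-1/5}.
\end{equation}
Lemma~\ref{l:schur} now gives the bound on $\Cov(F)$.

By Lemma~\ref{l:def}(c), a copy of an unclean vertex with positive mass either is within distance $\ell$ of the root or has a rough ancestor at distance exactly $\ell$. Such copies thus have total mass $O(\eps^{-1/5})$. By \eqref{e:inf} with weights $e^\Omega$, the covariance matrix of the unclean spins has norm $O(\eps^{-1/5})$.

For clean $v$ put $\omega_v=e^{\Omega_v}M_{d(v)}/\sqrt{h_{d(v)}}$. If $z$ is a smooth copy of $v$, Lemma~\ref{l:def}(a) gives $\psi(y_z)\omega_v\le(1+\eps^c)M_{d(z)}e^{U_z}$. Let $r$ be clean, with $d=d(r)$. Its $d+1$ children are not defects and satisfy $D_i(K)\le\eta$. By Lemma~\ref{l:def}(a),
\[
\Var(x_r)=\Sigma_d+O(\eps^c),\qquad|\phi_{ri}'(y_i)|/\psi(y_i)=\sqrt{h_d}+O(\eps^c).
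\]
Combining \eqref{e:inf}, \eqref{e:mass} and the definition of $M_d$,
\[
\sum_{v\text{ clean}}|\Cov(x_r,x_v)|\,\omega_v\le\frac{1+\eps^c}\eps\,\Sigma_d(d+1)\sqrt{h_d}\,e^{\Omega_r}=\frac{1+\eps^c}\eps\cdot\frac{\omega_r}{2\deg r}.
\]
This weighted row sum bound implies, for every $f\in\R^V$,
\[
\Var\Big(\sum_{v\text{ clean}}f_vx_v\Big)\le\frac{1+\eps^c}\eps\sum_{v\text{ clean}}\frac{f_v^2}{2\deg v}.
\]
For $a\in\R^E$ take $f=\nabla^{\mathsf T}a$. By Cauchy--Schwarz the last sum is at most $|a|^2$, and $|f|\le C|a|$. Adding the standard deviations of the clean and unclean parts of $a\cdot\nabla x=f\cdot x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:typ}]
Work on the event of Lemma~\ref{l:pot}. Let $\Lambda$ be the centered log moment generating function of $\nabla x$ under the given pinning. Split $a=a'+a''+a'''$ according to whether an entry has absolute value at most $\eps^{11/10}/2$, between this and $\eps^{1/2}$, or above $\eps^{1/2}$. Put $\vartheta=\eps^{1/10}$. By boundedness of $\nabla x$ and convexity of $\Lambda$,
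\[
\Lambda(a)\le(1-\vartheta)\Lambda\Big(\frac{a'}{1-\vartheta}\Big)+\vartheta\Lambda\Big(\frac{a''}\vartheta\Big)+2\|a'''\|_1 .
\]
Lemma~\ref{l:cov} bounds the Hessian along the segment to $a'/(1-\vartheta)$. So the first term is at most $\frac{1+\eps^c}{2\eps}|a'|^2$. Along the segment to $a''/\vartheta$, the tilted measures are $2\kappa$-perturbations of $\mu$. By Lemma~\ref{l:resp}, the second term is at most
\[
C\kappa^{1/3}\|a''\|_1\le C\eps^{2/15-11/10}|a''|^2\le|a''|^2/(2\eps).
\]
The third term is at most $2\eps^{-1/2}|a'''|^2$. This proves the claim for $\nabla x$. The same argument applies to $F$.
\end{proof}

\section{The lower bound}\label{s:low}

We bound the relaxation time $t_{\rm rel}$ from below, which suffices because $\Tmix\ge(t_{\rm rel}-1)\log2$. If $\delta$ is bounded away from zero, take the empty graph, for which $t_{\rm rel}=n$. Otherwise $\delta=\delta_d$ for some $d\ge2$.

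Consider $(d+1)$-regular bipartite graphs with sides $V_+,V_-$ of size $N=\lfloor n/2\rfloor$. For odd $n$, add an isolated vertex at the end. Let $m(x)=\sum_{V_+}x_v-\sum_{V_-}x_v$, and let $Z(a)$ be the partition function with the extra factor $e^{am(x)}$. Put $A_{00}=\gamma$, $A_{11}=\beta$ and $A_{01}=A_{10}=1$. For a distribution $\pi$ on the support of $A$, with marginals $\pi_+,\pi_-$, define the Bethe functional
\[
\Phi_a(\pi)=(d+1)\big(\mathsf H(\pi)+\E_\pi\log A\big)+\sum_\pm\big((\log\lambda\pm a)\pi_\pm(1)-d\,\mathsf H(\pi_\pm)\big),
\]
where $\mathsf H$ is Shannon entropy. The function $\Phi(a)=\max_\pi\Phi_a(\pi)$ is even and convex.

After flipping the spins of $V_-$, every edge factor is log-supermodular. Ruozzi \cite{Ruo12} proved that the partition function of a binary model with log-supermodular factors is at least its Bethe partition function. So $Z(a)\ge e^{N\Phi(a)}$ for every such graph.

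For the bipartite configuration model, summing over edge-type counts and applying Stirling's formula gives $\E Z(0)\le N^Ce^{N\Phi(0)}$. The random multigraph is simple with probability at least $c$. Hence some simple graph satisfies
\begin{equation}\label{e:mgf}
\E_\mu e^{am}\ge N^{-C}e^{N(\Phi(a)-\Phi(0))}\qquad\text{for all }a\in\R .
\end{equation}

Let $a>0$ be small, and let $\pi$ maximize $\Phi_a$. It has the same support as $A$. Otherwise some missing cell lies in a row or column of positive mass, and moving mass $\theta$ to that cell gains at least $\theta\log(1/\theta)-O(\theta)$. Stationarity then gives $\pi_{ij}\propto A_{ij}e^{iy_++jy_-}$, where
\[
y_\pm=\log\lambda\pm a+d\phi(y_\mp).
\]
By \eqref{e:cubic}, $|y_\pm-y_d^*|\le Ca^{1/3}$. Write $y_\pm=y_d^*+\bar y\pm z$. Adding the two equations gives $\bar y=O(z^2)$. Subtracting them gives $a=\delta z+O(|z|^3)$. By symmetry and maximality, $\pi_+(1)\ge\pi_-(1)$. Thus
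\[
\pi_+(1)-\pi_-(1)=\pi_{10}-\pi_{01}\ge c|z|\ge c\min\{a/\delta,a^{1/3}\}.
\]
Evaluating $\Phi_{2a}$ at $\pi$ yields $\Phi(\pm2a)\ge\Phi(0)+c\min\{a^2/\delta,a^{4/3}\}$. Choose
\[
a^2=C\max\Big\{\frac{\delta\log N}N,\Big(\frac{\log N}N\Big)^{3/2}\Big\}
\]
with $C$ large. Then \eqref{e:mgf} gives $\E_\mu e^{\pm2am}>2$ for both signs.

We finish with the standard concentration argument from a spectral gap \cite{GM83}. One Glauber step changes $m$ by at most $1$. The Poincar\'e inequality for $e^{\theta m/2}$ therefore gives
\[
(1-t_{\rm rel}\theta^2/4)\,\E_\mu e^{\theta m}\le\big(\E_\mu e^{\theta m/2}\big)^2 .
\]
If $t_{\rm rel}\theta^2\le1$, iteration gives $\E_\mu e^{\theta m}\le2e^{\theta\E_\mu m}$, which is at most $2$ for one sign of $\theta$. Hence $t_{\rm rel}>1/(4a^2)$. This is the lower bound in Theorem~\ref{t:main}.\qed

\appendix
\section{Proof of main results}\label{s:main}

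\begin{proof}[Proof of Lemma~\ref{l:loss}]
Let $\nu^f=f\nu/\nu(f)$, so that $\Ent_\nu f=\nu(f)\,\mathrm{KL}(\nu^f\|\nu)$. The process $\nu(f)$ is a martingale, and $\E\Ent_\nu f=\mu(f\log f)-\E[\nu(f)\log\nu(f)]$.

Under the Gaussian observation, $\nu(f)$ has diffusion vector $\Cov_\nu(f,\nabla x)$. Under the edge observation, it is multiplied by $\nu^f(A)/\nu(A)$ at rate $\nu(A)$. By It\^o's formula, $\mathcal L(\nu)/\nu(f)$ equals, respectively,
\[
\tfrac12\big|\nu^f(\nabla x)-\nu(\nabla x)\big|^2\qquad\text{and}\qquad\sum_A\Big(\nu^f(A)\log\frac{\nu^f(A)}{\nu(A)}-\nu^f(A)+\nu(A)\Big).
\]
By Pinsker's inequality and data processing, each coordinate contributes at most $\mathrm{KL}(\nu^f\|\nu)$. This gives the bound $Cn$.

For an $S$-subgaussian vector $X$, the variational formula for relative entropy gives $\frac12|\nu^f(X)-\nu(X)|^2\le S\,\mathrm{KL}(\nu^f\|\nu)$. This proves (a). It also proves (b), because the summand for $A$ is at most $(\nu^f(A)-\nu(A))^2/\nu(A)$ and nonzero values of $\nu(A)$ are at least $c$.
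\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
It remains to prove the upper bound. Let $\delta_*=\max\{\delta,n^{-1/2}\}$, $\eps_0=(\log n)^{-C_0}$ and $t_1=\eps_0^3$. We may assume $C_0\ge3$. Fix $f>0$ with $\mu(f)=1$, and observe $\sigma\sim\mu$ in three stages. In each stage we find a deterministic rate $r$ such that $\mathcal L(\nu)\le r\Ent_\nu f$, outside an exceptional event for the noise.
\begin{enumerate}
\item Run the edge observation for time $n^{-1/2}$. By Lemma~\ref{l:worst}(a) we can take $r=C\sqrt n$. By \eqref{e:soft}, the posterior is then a pinning of a system with gap at least $c\delta_*$.
\item Run the Gaussian observation for time $t_1$. At time $t$, apply Theorem~\ref{t:typ} to that system with $\eps=t+\min\{c\delta_*,t_1\}$. We can take $r=(1+\eps^c)/\eps$.
\item Run the edge observation for a further time $s_0$. After time $s$, the posterior is a pinning of the Gaussian posterior at time $t_1$ of a system with gap at least $cs$. For $s\le\eps_0$, apply Theorem~\ref{t:typ} with $\eps=t_1+cs$. For $s>\eps_0$, the Gaussian observation is a perturbation of size $O(\sqrt{t_1}\log n)=o(s)$ with probability at least $1-n^{-5}$, so Lemma~\ref{l:worst}(b) applies. In both cases we can take $r=C/(t_1+s)$.
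\end{enumerate}
Over the three stages,
\[
\int r\le\log(1/\delta_*)+C\log\log n .
\]

At each fixed time, let $\mathcal B$ be the event that the posterior violates the stated bound. It is determined by the observations. It is also contained in an event of probability at most $n^{-5}$ that depends only on the Brownian motion, and is thus independent of $\sigma$. Put $\bar f=f\log f-f+1\ge0$. Since $\Ent_\nu f\le\nu(\bar f)$,
\begin{equation}\label{e:bad}
\E[\mathbf 1_{\mathcal B}\Ent_\nu f]\le\E[\mathbf 1_{\mathcal B}\bar f(\sigma)]\le n^{-5}\Ent_\mu f .
\end{equation}
So $\E\Ent_\nu f$ decreases at rate at most $r\,\E\Ent_\nu f+Cn^{-4}\Ent_\mu f$. By Gr\"onwall's inequality, the final posterior satisfies
\[
\E\Ent_\nu f\ge\delta_*(\log n)^{-C}\Ent_\mu f .
\]

Outside an event of the same kind, the final posterior is an $o(1)$-perturbation of a system with gap at least $cs_0$. By Lemma~\ref{l:worst}(b) and Theorem~\ref{t:clv}, it satisfies approximate tensorization with constant $C$. Jensen's inequality gives $\E\,\nu(\Ent_vf)\le\mu(\Ent_vf)$. Using \eqref{e:bad} once more,
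\[
\E\Ent_\nu f\le C\sum_v\mu(\Ent_vf)+n^{-5}\Ent_\mu f .
\]
The last two displays show that $\mu$ satisfies approximate tensorization with constant $(\log n)^C/\delta_*$. The mixing bound follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:hc} and~\ref{t:is}]
For the hardcore model, $1-\delta_d=dR_d^*/(1+R_d^*)$, where $R_d^*(1+R_d^*)^d=\lambda$. This has positive derivative in $\lambda$, and equals $1$ at $\lambda=d^d/(d-1)^{d+1}$, a value that decreases in $d$. For the Ising model with $\lambda=1$, we have $1-\delta_d=d(1-\beta)/(1+\beta)$. In both cases $\delta=\Theta(\theta)$, and the parameters with $0\le\theta\le1/2$ form an admissible set. Apply Theorem~\ref{t:main}.
\end{proof}

\end{document}
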